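\documentclass{amsart}
\usepackage{amssymb}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\uhr}{{\upharpoonright}}
\newcommand{\RCA}{\mathsf{RCA}}
\newcommand{\WKL}{\mathsf{WKL}}
\newcommand{\WWKL}{\mathsf{WWKL}}
\newcommand{\ACA}{\mathsf{ACA}}
\newcommand{\TT}{\mathsf{TT}}
\newcommand{\RT}{\mathsf{RT}}
\newcommand{\Psf}{\mathsf{P}}
\newcommand{\Qsf}{\mathsf{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\bq}{\mathbf{q}}
\newcommand{\bw}{\mathbf{w}}
\newcommand{\bU}{\mathbf{U}}

\title{The Strength of Cone Avoiding Principles:\\ Factoring out Weak K\"onig's Lemma}
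\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Ramsey's theorem and the tree theorem for pairs were separated from $\ACA_0$ by cone avoidance, and later from $\WKL_0$ by the stronger property of avoiding bounded enumerations. We show that, for arbitrary $\Pi^1_2$ sentences, the two properties differ exactly by Weak K\"onig's Lemma: a sentence admits cone avoidance if and only if it is equivalent over $\WKL_0$ to a canonical weakening of it that avoids bounded enumerations. Assuming analytic determinacy and comparing sentences over $\omega$-models on a cone, it follows that every $\Pi^1_2$ sentence strictly between $\WKL_0$ and $\ACA_0$ splits into $\WKL_0$ and a principle that does not imply $\WWKL$, and that $\ACA_0$ is the only true $\Pi^1_2$ theory strictly above $\WKL_0$ that cannot be split.
\end{abstract}

\maketitle

\section{Introduction}

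Let $\RT^2_k$ denote Ramsey's theorem for pairs and $k$ colors, and let $\TT^2_k$ denote its analog for pairs of compatible nodes in the full binary tree. The position of $\RT^2_k$ relative to the major subsystems of second order arithmetic was determined in two steps. Seetapun \cite{SS} proved that it admits \emph{cone avoidance}, and so does not imply $\ACA_0$. Seventeen years later Liu \cite{Liu12} proved that it does not imply Weak K\"onig's Lemma ($\WKL$). He then isolated a stronger property, \emph{avoidance of bounded enumeration}, which also rules out Weak Weak K\"onig's Lemma ($\WWKL$) \cite{Liu15}. For $\TT^2_k$ the first step was taken by Dzhafarov and Patey \cite{DP} and the second by Chong, Li, Liu and Yang \cite{CLLY}. In both cases the second step required a new combinatorial analysis of the principle at hand.

The first property does not imply the second, since $\WKL$ itself admits cone avoidance \cite{JS}. Downey, Greenberg, Harrison-Trainor, Patey and Turetsky \cite{DGHPT} compared such properties for arbitrary problems. They proved that cone avoidance is equivalent to preservation of one hyperimmunity, and they recorded that the hierarchy of bounded enumeration properties lies strictly above the hierarchy of hyperimmunity properties. One may ask whether a principle can fall between the two for any reason other than an appeal to $\WKL$. Our main result says that it cannot. The terms are defined in Section~\ref{secpre}.

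\begin{theorem}[Main Theorem]\label{main}
To every $\Pi^1_2$ sentence $\Psf$ one can associate a $\Pi^1_2$ sentence $\Psf^*$ such that:
\begin{enumerate}
\item[(i)] $\RCA_0\vdash\Psf\to\Psf^*$ and $\WKL_0\vdash\Psf^*\to\Psf$.
\item[(ii)] $\Psf$ admits cone avoidance if and only if $\Psf^*$ admits avoidance of bounded enumeration.
\item[(iii)] For $1\le n\le\omega$, $\Psf$ preserves $n$ hyperimmunities if and only if $\Psf^*$ admits avoidance of bounded enumeration for $n$ sets.
\end{enumerate}
\end{theorem}

Informally, $\Psf^*$ asks for an infinite binary tree all of whose paths are solutions to the given instance of $\Psf$. Nothing is assumed about the form of $\Psf$. Thus the passage from Seetapun's theorem to Liu's holds for every $\Pi^1_2$ sentence, up to equivalence over $\WKL_0$. The theorem does not replace \cite{Liu15} or \cite{CLLY}, which concern $\Psf$ itself.

\begin{corollary}\label{coraxiom}
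The theory of all $\Pi^1_2$ sentences that admit cone avoidance is axiomatized over $\WKL_0$ by those that admit avoidance of bounded enumeration. Every set belongs to an $\omega$-model in which all the latter sentences hold and $\WWKL$ fails.
\end{corollary}

Theorem~\ref{main} also bears on the question of why so many theorems are equivalent to one of a few systems (see \cite{Mon}). The familiar theories strictly between $\WKL_0$ and $\ACA_0$ are conjunctions, such as $\WKL_0+\RT^2_2$ and $\WKL_0+\TT^2_2$. Day \cite{Day} found a theorem of topological dynamics in this interval that is not presented as a conjunction. Known splittings of natural theorems are few \cite{San}; the best known is that of $\RT^2_2$ in \cite{CJS}.

To ask in general which sentences split, one must exclude conjuncts such as ``if $\emptyset'$ exists then $\Psf$'', whose weakness disappears in the presence of a parameter. So we say that $\Psf$ implies $\Qsf$ \emph{on a cone} if there is a set $B$ such that every $\omega$-model of $\RCA_0+\Psf$ containing $B$ satisfies $\Qsf$. A $\Pi^1_2$ sentence is \emph{indecomposable} if, whenever it is equivalent on a cone to a conjunction of two $\Pi^1_2$ sentences, it is equivalent on a cone to one of them. Let $\ACA$ state that every set has a Turing jump.

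\begin{theorem}\label{thsplit}
Assume analytic determinacy. Let $\Psf$ be a true $\Pi^1_2$ sentence, and understand all implications on a cone.
\begin{enumerate}
\item[(i)] If $\Psf$ does not imply $\ACA$, then $\Psf^*$ does not imply $\WWKL$. Hence if $\Psf$ is strictly between $\WKL$ and $\ACA$, it is the conjunction of the incomparable sentences $\WKL$ and $\Psf^*$.
\item[(ii)] $\ACA$ is indecomposable.
\item[(iii)] If $\Psf$ is indecomposable and implies $\WWKL$, then either $\Psf$ is equivalent to $\ACA$ or $\WKL$ implies $\Psf$.
\end{enumerate}
In particular, $\ACA$ is the only indecomposable true $\Pi^1_2$ sentence strictly above $\WKL$.
\end{theorem}

Determinacy is used only to pass from the failure of an implication to cone avoidance. Theorem~\ref{main} is a theorem of $\mathsf{ZFC}$.

In Section~\ref{secpre} we reduce Theorem~\ref{main} to a basis theorem for analytic classes (Theorem~\ref{basis}). Its proof builds a tree while promising to keep finitely many solutions as paths. The difficulty is that solutions which are harmless one at a time may compute a great deal together. Section~\ref{sectests} introduces \emph{tests}, which detect classes of solutions that can safely be combined. Section~\ref{sectree} extracts a kernel of such classes, in a way that is invariant under a group of symmetries, and builds the tree. Theorem~\ref{thsplit} is proved in Section~\ref{secsplit}, and the last section lists some questions.

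We borrow several ideas. The symmetric Scott ideal comes from Simpson, Tanaka and Yamazaki \cite{STY}. The coding in Lemma~\ref{lemkill} is in the style of Posner and Robinson \cite{PR} and of \cite{DGHPT}. The use of compactness over colorings in Lemma~\ref{lemproduct} goes back to \cite{SS,DJ}, and merging finitely many enumerations into one is a device of Liu \cite{Liu15}. A precedent for Theorem~\ref{basis}, for classes of positive measure, is the work of Cholak, Greenberg and Miller \cite{CGM} on $G_\delta$-regularity.

\section{Preliminaries}\label{secpre}

\subsection{Notations and terminologies}

We follow \cite{Sim} for reverse mathematics and \cite{Jech} for forcing and absoluteness. The set of binary strings of length $m$ is $2^m$, and $[\sigma]$ is the cylinder determined by $\sigma$. Trees are closed under initial segments, and $[T]$ is the set of paths through $T$. Nodes of a tree on $2\times\omega$ are pairs $(\sigma,\tau)$ of strings of equal length. Finite objects, including clopen subsets of $2^\omega$, are coded by integers.

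A Turing ideal $I$ is a \emph{Scott ideal} if every infinite binary tree in $I$ has a path in $I$. A set is \emph{$I$-c.e.} if it is c.e.\ in a member of $I$. An open set is $I$-c.e.\ if it is the union of an $I$-c.e.\ set of cylinders. A function $f$ is \emph{$W$-hyperimmune} if no $W$-computable function $t$ satisfies $t(m)\ge f(m)$ for all $m$, or equivalently for almost all $m$.

A \emph{problem} assigns a class of solutions to each of its instances. A sentence $\forall X\exists Y\,\theta(X,Y)$ with $\theta$ arithmetical is regarded as a problem in the usual way.

\begin{definition}[\cite{Liu15,CLLY}]
An \emph{$l$-enumeration} of $S\subseteq2^{<\omega}$ is a function $g$ such that $g(m)\subseteq2^m$, $|g(m)|\le l$ and $g(m)\cap S\ne\emptyset$ for all $m$. A \emph{bounded enumeration} is an $l$-enumeration for some $l$.
\end{definition}

\begin{definition}
Let $\Psf$ be a problem and $1\le n\le\omega$. In each clause $D$ is any set, and $X\le_TD$ is any instance.
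\begin{enumerate}
\item[(i)] $\Psf$ admits \emph{cone avoidance} if whenever $C\not\le_TD$, $X$ has a solution $Y$ with $C\not\le_TD\oplus Y$.
\item[(ii)] $\Psf$ \emph{preserves $n$ hyperimmunities} if whenever $f_i$ $(i<n)$ are $D$-hyperimmune, $X$ has a solution $Y$ such that every $f_i$ is $(D\oplus Y)$-hyperimmune.
\item[(iii)] $\Psf$ admits \emph{avoidance of bounded enumeration for $n$ sets} if whenever $D$ computes no bounded enumeration of any $S_i$ $(i<n)$, $X$ has a solution $Y$ such that $D\oplus Y$ computes none either. We omit ``for $n$ sets'' when $n=1$.
\end{enumerate}
\end{definition}

\begin{theorem}[\cite{DGHPT}]\label{thdghpt}
A problem admits cone avoidance if and only if it preserves one hyperimmunity.
\end{theorem}

The next two lemmas are essentially known (see \cite{DGHPT}, where the first is credited to Patey). We include proofs of the forms that we need.

\begin{lemma}\label{lemlimit}
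Suppose countably many closed subsets of $\omega^\omega$ have no $D$-computable member, and let $h\in\omega^\omega$. There is a function $g$ with $\lim_sg(m,s)=h(m)$ for all $m$, such that none of the closed sets has a $(D\oplus g)$-computable member.
\end{lemma}

\begin{proof}
Build $g$ by finite extensions. At stage $k$, new values $g(m,s)$ with $m<k$ must equal $h(m)$. Consider a functional $\Phi$ and one of the closed sets. If some permitted extension makes $\Phi^{D\oplus g}$ begin with a string that has no extension in the closed set, take it. If some permitted extension has no further permitted extension making $\Phi^{D\oplus g}$ converge at some fixed argument, take it. One of these cases occurs, since otherwise $D$ computes a member of the closed set by successive searches.
\end{proof}

The $l$-enumerations of a set form a closed subset of $\omega^\omega$, and so does a singleton. Lemma~\ref{lemlimit} therefore applies both to bounded enumerations and to cones.

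\begin{lemma}\label{lemconverse}
A problem that admits avoidance of bounded enumeration for $n$ sets preserves $n$ hyperimmunities.
\end{lemma}

\begin{proof}
Let $f_i$ $(i<n)$ be $D$-hyperimmune. We define $G(i,m,k)\in2^m$ and put $S_i=\{G(i,m,k):m\in\omega,\ k\ge f_i(m)\}$. If $t\ge f_i$ everywhere, then $m\mapsto\{G(i,m,t(m))\}$ is a $1$-enumeration of $S_i$. So it suffices to ensure that $D\oplus G$ computes no bounded enumeration of any $S_i$.

At each stage finitely many columns $G(i,m,\cdot)$ are defined, each eventually constant, and the rest are undefined. Consider $\Phi$, $l$ and $i$. For each $m$ with $2^m>l$ and column $(i,m)$ undefined, search for a finite function $\gamma$ on the undefined columns that makes $\Phi^{D\oplus(G\cup\gamma)}(m)$ converge to a set of at most $l$ strings. If some search fails, no action is needed. Otherwise the searches are $D$-computable, so for some $m$ the resulting $\gamma$ mentions only values $k<f_i(m)$. Adopt this $\gamma$, and fill the rest of column $(i,m)$ with a string of length $m$ outside the computed set. Complete the other columns touched by $\gamma$, and one new column, with constants.
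\end{proof}

\subsection{The main result}

Fix $\Psf=\forall X\exists Y\,\theta(X,Y)$. By the normal form theorem there is a tree $T^X$ on $2\times\omega$, computable uniformly in $X$, such that $\theta(X,Y)$ holds if and only if $(Y,f)\in[T^X]$ for some $f$. For a tree $T$ on $2\times\omega$, a binary tree $V$ and $h\in\omega^\omega$, consider the condition
\begin{equation}\label{eqcert}
\forall m\ \exists m'\ge m\ \forall\sigma\in V\cap2^{m'}\ \exists\tau\in\omega^m\ \big[\,(\forall j<m)\ \tau(j)\le h(j)\ \text{ and }\ (\sigma\uhr m,\tau)\in T\,\big].
\end{equation}
By K\"onig's lemma, \eqref{eqcert} implies that $[V]$ is contained in the projection of $[T]$.

\begin{definition}
A \emph{certificate} for $X$ is a pair $(V,g)$ such that $V$ is an infinite binary tree, $h(m)=\lim_sg(m,s)$ exists for all $m$, and \eqref{eqcert} holds for $T^X$, $V$ and $h$. Let $\mathrm{Bad}(U)$ say that $U$ codes a set $X$, a certificate $(V,g)$ for $X$, and a path $Y$ through $V$ with $\neg\theta(X,Y)$. Both notions are arithmetical. The sentence $\Psf^*$ is
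\[
\forall X\,\forall U\,\exists Y\,\big[\,\theta(X,Y)\ \vee\ (\neg\mathrm{Bad}(U)\wedge Y\text{ is a certificate for }X)\,\big].
\]
\end{definition}

No set actually satisfies $\mathrm{Bad}$; the clause is there only for the sake of nonstandard models. As a problem, $\Psf^*$ asks for a solution to $X$ or a certificate for $X$. The substance of Theorem~\ref{main} is the following basis theorem, in which no effectivity is assumed of $T$.

\begin{theorem}\label{basis}
Let $1\le n\le\omega$, let $D$ be a set, and let $\mathcal C\subseteq2^\omega$ be the projection of $[T]$ for a tree $T$ on $2\times\omega$. Assume:
\begin{enumerate}
\item[(H)] Whenever $W\ge_TD$ and $f_i$ $(i<n)$ are $W$-hyperimmune, there is $Y\in\mathcal C$ such that every $f_i$ is $(W\oplus Y)$-hyperimmune.
\end{enumerate}
Suppose $D$ computes no bounded enumeration of any of the sets $S_i$ $(i<n)$. Then there are an infinite binary tree $V$ and a function $h$ satisfying \eqref{eqcert}, such that $D\oplus V$ computes no bounded enumeration of any $S_i$.
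\end{theorem}

\begin{proof}[Proof of Theorem~\ref{main} from Theorem~\ref{basis}]
(i) The first implication is trivial. For the second, argue in $\WKL_0+\Psf^*$ and fix $X$. If some $U$ satisfies $\mathrm{Bad}(U)$, then $\Psf^*$ applied to $(X,U)$ gives a solution to $X$. Otherwise $\Psf^*$ gives a solution or a certificate $(V,g)$. In the latter case $V$ has a path $Y$, and $\theta(X,Y)$ holds because no set satisfies $\mathrm{Bad}$.

(iii) Suppose $\Psf$ preserves $n$ hyperimmunities, $X\le_TD$, and $D$ computes no bounded enumeration of any $S_i$. The class of solutions to $X$ satisfies (H). Take $V$ and $h$ from Theorem~\ref{basis}. Lemma~\ref{lemlimit}, applied over $D\oplus V$, gives $g$ with limit $h$ such that $D\oplus V\oplus g$ computes no bounded enumeration of any $S_i$. The pair $(V,g)$ is a certificate for $X$.

Conversely, suppose $\Psf^*$ admits avoidance of bounded enumeration for $n$ sets. By Lemma~\ref{lemconverse} it preserves $n$ hyperimmunities. If the $\Psf^*$-solution so obtained is a certificate $(V,g)$, apply the hyperimmune-free basis theorem \cite{JS}. It gives $Y\in[V]$ such that every $(D\oplus V\oplus Y)$-computable function is dominated by a $(D\oplus V)$-computable one. This $Y$ is the required $\Psf$-solution.

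Part (ii) follows from (iii) and Theorem~\ref{thdghpt}.
\end{proof}

\section{Tests over a generic Scott ideal}\label{sectests}

In this section and the next, fix $n$, $D$, $T$, $\mathcal C$ and the sets $S_i$ as in Theorem~\ref{basis}. Hypothesis (H) is $\Pi^1_2$ in these parameters, so it holds in every forcing extension by Shoenfield's theorem. The conclusion is $\Sigma^1_1$. It therefore suffices to prove the conclusion in some forcing extension. Analytic sets are always interpreted through their codes.

\subsection{The generic ideal}

Let $\PP_0$ consist of the nonempty $\Pi^{0,D}_1$ subsets of $(2^\omega)^\omega$ that restrict only finitely many coordinates, ordered by inclusion. A generic filter determines a point $\bar G=(G_j)_{j\in\omega}$ lying in all of its members. Let $I$ be the Turing ideal generated by $D$ and the sets $G_j$.

The countable ideal $I$ is a Scott ideal. Indeed, given a condition and $k$, choose an unrestricted coordinate $j\ge k$. Requiring $G_j$ to be a $\{0,1\}$-valued diagonally noncomputable function relative to $D\oplus G_0\oplus\dots\oplus G_{k-1}$ gives an extension of the condition.

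A \emph{selector} is a function $\psi$ \emph{in the ground model} such that $\psi(m)\subseteq2^m$ for all $m$ and $\sup_m|\psi(m)|<\infty$. The pointwise union of finitely many selectors is a selector. For the rest of this section we work in any forcing extension containing $\bar G$.

\subsection{Free families}

Let $\bq=(q_1,\dots,q_k)$ be a finite, possibly empty, family of analytic subsets of $2^\omega$. A \emph{cover} of $\bq$ is a tuple $\bU$ of $I$-c.e.\ open sets with $q_j\subseteq U_j$ for all $j$. A tuple $\bw$ of clopen sets \emph{meets} $\bq$ if $w_j\cap q_j\ne\emptyset$ for some $j$. Inclusion between tuples is understood coordinatewise.

\begin{definition}\label{deftest}
Let $i<n$. An \emph{$i$-test} for $\bq$ is an $I$-c.e.\ set $M$ of pairs $(x,\bw)$, where $x$ is a finite set of strings and $\bw$ is a $k$-tuple of clopen sets, such that:
\begin{enumerate}
\item[(T1)] If $(x,\bw)\in M$, then $x\cap S_i\ne\emptyset$ or $\bw$ meets $\bq$.
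\item[(T2)] There is a selector $\psi$ such that, for every $m$ and every cover $\bU$ of $\bq$, some $(x,\bw)\in M$ has $x\subseteq\psi(m)$ and $\bw\subseteq\bU$.
\end{enumerate}
An indexed family of analytic sets is \emph{$i$-free} if no finite subfamily has an $i$-test. A finite collection of analytic sets is \emph{$i$-coherent} if there is a finite $i$-free family $\bq$ such that $(p,\bq)$ has an $i$-test for each $p$ in the collection.
\end{definition}

A test for a subfamily gives a test for a larger finite family, by padding with empty clopen sets. Whether an open set contains or meets an analytic set is absolute, and $I$ and the set of selectors are fixed. Hence being $i$-free is absolute between the extensions we consider, and being $i$-coherent is upward absolute.

The next lemma is the reason why selectors must come from the ground model.

\begin{lemma}\label{lemempty}
The empty family is $i$-free.
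\end{lemma}

\begin{proof}
Otherwise there are a selector $\psi$ and an $I$-c.e.\ collection $M$ of finite sets, each meeting $S_i$, such that every $\psi(m)$ contains a member of $M$. Write $M=M^{\bar G}$ for a $D$-c.e.\ operator that reads finitely many coordinates. Choose a condition $\mathcal P$ in the generic filter forcing that every $\psi(m)$ contains a member of $M^{\bar G}$. Put
\[
M^*=\{x:\text{ for every }\bar H\in\mathcal P,\ x\text{ contains a member of }M^{\bar H}\}.
\]
By compactness $M^*$ is $D$-c.e. Every $x\in M^*$ meets $S_i$, because $\bar G\in\mathcal P$. Moreover $\psi(m)\in M^*$ for every $m$. For if not, the points $\bar H\in\mathcal P$ such that $\psi(m)$ contains no member of $M^{\bar H}$ form a condition, contrary to the choice of $\mathcal P$. Let $l$ bound the sizes $|\psi(m)|$. Searching $M^*$ for a subset of $2^m$ of size at most $l$ gives a $D$-computable $l$-enumeration of $S_i$, a contradiction.
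\end{proof}

Hypothesis (H) is used only in the following lemma. It says that free families can be discarded.

\begin{lemma}\label{lemkill}
For each $i<n$, let $(q_{i,j})_{j<J_i}$ be an $i$-free family, where $J_i\le\omega$. Then some $Y\in\mathcal C$ lies in none of the sets $q_{i,j}$.
\end{lemma}

\begin{proof}
Let integers code finite sequences of clopen sets, with $0$ coding the empty sequence. Let $c_j(a)$ be the $j$th term of the sequence coded by $a$, and let $c_j(a)=2^\omega$ if there is no such term. We define functions $g(i,m,k)$ and $f_i(m)$, and put $W=D\oplus g$. At each stage finitely many columns $g(i,m,\cdot)$ are completely defined, each belonging to $I$, and the others are undefined. We set $f_i(m)=0$ unless specified otherwise.

Stage $s$ treats one pair $(i,e)$, and every pair is treated at some stage. Let $r=\min(s,J_i)$ and $\bq=(q_{i,j})_{j<r}$. Choose $m$ such that column $(i,m)$ is undefined. For a finite function $\gamma$ on the undefined columns, define $\bw^\gamma=(w^\gamma_j)_{j<r}$ by
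\[
w^\gamma_j=\bigcup\{c_j(\gamma(i,m,k)):(i,m,k)\in\operatorname{dom}\gamma\}.
\]
The set $M=\{(\emptyset,\bw^\gamma):\Phi_e^{D\oplus(g\cup\gamma)}(m)\downarrow\}$ is $I$-c.e., and it is not an $i$-test for $\bq$.

\medskip\noindent\textbf{Case 1.} (T1) fails. Then some $\gamma$ makes the computation converge while $\bw^\gamma$ does not meet $\bq$. Adopt $\gamma$. Choose $f_i(m)$ larger than the computed value and larger than every $k$ with $(i,m,k)\in\operatorname{dom}\gamma$. Fill the remaining places $k<f_i(m)$ of column $(i,m)$ with the code of a sequence of $r$ empty sets. Fill the rest of this column, and of the other columns touched by $\gamma$, with $0$.

\medskip\noindent\textbf{Case 2.} Otherwise. Then (T2) fails, in particular for the selector with constant value $\emptyset$. So there is a cover $\bU$ of $\bq$ containing no $\bw$ with $(\emptyset,\bw)\in M$. Define column $(i,m)$ to be a member of $I$ that consists of codes of sequences of length $r$ and satisfies $\bigcup_kc_j(g(i,m,k))=U_j$ for $j<r$. However $g$ is completed, $\Phi_e^W(m)$ diverges.

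\medskip
End the stage by filling the first undefined column with $0$. The two cases ensure that every $f_i$ is $W$-hyperimmune.

Now suppose $Y\in q_{i,j}$, and let $t(m)$ be the least $k$ with $Y\in c_j(g(i,m,k))$. Such a $k$ exists for every column, so $t\le_TW\oplus Y$. If $f_i(m)$ was defined in Case 1 at a stage $s>j$, then $c_j(g(i,m,k))$ is disjoint from $q_{i,j}$ for all $k<f_i(m)$. Hence $t(m)\ge f_i(m)$ for almost all $m$, and $f_i$ is not $(W\oplus Y)$-hyperimmune. The set $Y$ given by (H) is therefore as required.
\end{proof}

\subsection{Products of coherent classes}

Coherent classes can be used simultaneously, in the following sense.

\begin{lemma}\label{lemproduct}
Let $p_1,\dots,p_k$ be $i$-coherent, where $k\ge1$. For $m\in\omega$ and $x\subseteq2^m$, let $R_{m,x}\subseteq(2^\omega)^k$ be uniformly $D$-c.e.\ open sets. Suppose $R_{m,x}$ is disjoint from $p_1\times\dots\times p_k$ whenever $x\cap S_i=\emptyset$. Then for every selector $\psi$ there are $m$ and $I$-c.e.\ open sets $O_1,\dots,O_k$ such that
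\[
(p_1\setminus O_1)\times\dots\times(p_k\setminus O_k)
\]
is nonempty and disjoint from $R_{m,\psi(m)}$.
\end{lemma}

\begin{proof}
Suppose the conclusion fails for $\psi$. Fix a finite $i$-free family $\bq$ and, for $1\le r\le k$, an $i$-test $M_r$ for $(p_r,\bq)$ with selector $\psi_r$. We obtain a contradiction by constructing an $i$-test for $\bq$.

Write $R_{m,x}$ as the union of a uniformly $D$-c.e.\ list of boxes $[\sigma_1]\times\dots\times[\sigma_k]$. A \emph{coloring} $\chi$ assigns to every box a number in $\{1,\dots,k\}$. The colorings form a computably compact space. Let $O_r(m,x,\chi)$ be the union of the sides $[\sigma_r]$ of the boxes of color $r$ in the list for $R_{m,x}$. This open set is uniformly $(D\oplus\chi)$-c.e. Each box in the list has a side inside the corresponding set $O_r(m,x,\chi)$, so
\begin{equation}\label{eqbox}
R_{m,x}\cap\prod_{r}\big(2^\omega\setminus O_r(m,x,\chi)\big)=\emptyset.
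\end{equation}

Say that $(z,\bw)$ \emph{handles} $(m,x,\chi)$ if there are $r$ and $(z',(u,\bw'))\in M_r$ with
\[
z'\subseteq z,\qquad u\subseteq O_r(m,x,\chi),\qquad\bw'\subseteq\bw.
\]
Let $M$ be the set of $(z,\bw)$ for which there are $m$ and $x\subseteq z\cap2^m$ such that $(z,\bw)$ handles $(m,x,\chi)$ for every coloring $\chi$. By compactness $M$ is $I$-c.e.

To verify (T1), suppose $(z,\bw)\in M$ via $m$ and $x$, while $z\cap S_i=\emptyset$ and $\bw$ does not meet $\bq$. Then $x\cap S_i=\emptyset$. So every box in the list for $R_{m,x}$ has a side $[\sigma_r]$ disjoint from $p_r$. Color each such box by such an $r$. For this coloring, $O_r(m,x,\chi)\cap p_r=\emptyset$ for all $r$. The element of $M_r$ witnessing that $(z,\bw)$ handles $(m,x,\chi)$ then violates (T1) for $M_r$.

To verify (T2), let $\psi^*$ be the pointwise union of $\psi,\psi_1,\dots,\psi_k$. Fix $m$ and a cover $\bU$ of $\bq$, and put $x=\psi(m)$ and $z=\psi^*(m)$. Let $\mathcal O$ be the set of colorings $\chi$ such that $(z,\bw)$ handles $(m,x,\chi)$ for some $\bw\subseteq\bU$. This is an $I$-c.e.\ open set.

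If $\chi\in I$, the sets $O_r(m,x,\chi)$ are $I$-c.e. By \eqref{eqbox} and the failure of the conclusion, one of them contains the corresponding $p_r$. Condition (T2) for $M_r$ then shows that $\chi\in\mathcal O$. Thus the complement of $\mathcal O$ has no member in $I$. Since $I$ is a Scott ideal, the complement is empty. By compactness finitely many tuples $\bw\subseteq\bU$ account for all colorings, and their coordinatewise union $\bw^*$ satisfies $(z,\bw^*)\in M$.
\end{proof}

\section{Trees of solutions}\label{sectree}

\subsection{An invariant kernel}

A \emph{piece} is a pair $b=(s,U)$, where $s\in T$ and $U$ is an $I$-c.e.\ open subset of $2^\omega$. We also write $b$ for the closed set
\[
\{(Y,f)\in[T]:(Y,f)\text{ extends }s\text{ and }Y\notin U\}.
\]
The set $\mathcal B$ of pieces is countable. For $y\subseteq\mathcal B$ let $K_y=[T]\setminus\bigcup y$, and let $p_y(b)\subseteq2^\omega$ be the projection of $b\cap K_y$. This is an analytic set.

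\begin{proposition}\label{propkernel}
In some forcing extension containing $\bar G$ there is $y\subseteq\mathcal B$ such that:
\begin{enumerate}
\item[(a)] $K_y\ne\emptyset$.
\item[(b)] For each $i<n$, every finite collection of nonempty sets of the form $p_y(b)$ is $i$-coherent.
\item[(c)] Every set of integers definable from $I$, $y$ and parameters in the ground model belongs to the ground model.
\end{enumerate}
\end{proposition}

Parts (a) and (b) will come from repeatedly discarding free families of pieces. This involves choices, since two classes may be free separately but not together. To obtain (c), we make the choices generically in a minimal invariant closed set.

\begin{proof}
Let $\Gamma$ be the group of permutations of $\omega$ with finite support. It acts on $\PP_0$ by permuting coordinates. Call a name $\dot a$ \emph{invariant} if $\pi\dot a=\dot a$ is forced for all $\pi\in\Gamma$. The sets $I$ and $\mathcal B$ have invariant names, and so does anything defined from sets with invariant names and ground model parameters.

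We define a finite support iteration $(\PP_\alpha)_{\alpha\le\omega_1}$ of countable forcings, beginning with $\PP_0$, with compatible actions of $\Gamma$. Step $\alpha$ adds a set $x_\alpha\subseteq n\times\mathcal B$. Put
\[
y_\alpha=\{b:(i,b)\in x_\beta\text{ for some }i<n\text{ and }\beta<\alpha\},
\]
and let $\mathcal A_{i,\alpha}$ be the family of sets $p_{y_\beta}(b)$, indexed by the pairs $(\beta,b)$ with $\beta<\alpha$ and $(i,b)\in x_\beta$. We maintain:
\begin{enumerate}
\item[(1)] For all $\mathsf p,\mathsf p'\in\PP_\alpha$ there is $\pi\in\Gamma$ such that $\pi\mathsf p$ is compatible with $\mathsf p'$.
\item[(2)] Each $x_\beta$ with $\beta<\alpha$ has an invariant name.
\item[(3)] $\mathcal A_{i,\alpha}$ is forced to be $i$-free for each $i<n$.
\end{enumerate}
By (1) and the symmetry lemma, the trivial condition decides every statement whose parameters have invariant names.

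For $\alpha=0$, (1) holds because conditions restricting disjoint sets of coordinates are compatible, and (3) is Lemma~\ref{lemempty}. All three properties pass to direct limits.

Suppose $\PP_\alpha$ is defined, and work in its extension. Call $x\subseteq n\times\mathcal B$ \emph{admissible} if for each $i<n$:
\begin{enumerate}
\item[(A1)] $\mathcal A_{i,\alpha}$ together with the sets $p_{y_\alpha}(b)$ for $(i,b)\in x$ is $i$-free.
\item[(A2)] Every finite collection of sets $p_{y_\alpha}(b)$ with $(i,b)\notin x$ is $i$-coherent.
\end{enumerate}
A failure of either condition is witnessed by finitely many values of the characteristic function of $x$. So the admissible sets form a closed subset $\mathcal X$ of $2^{n\times\mathcal B}$, and $\mathcal X$ has an invariant name.

We check that $\mathcal X\ne\emptyset$. By (3) there is a set $x$ that is maximal subject to (A1). If $(i,b)\notin x$, then by maximality $(p_{y_\alpha}(b),\bq_b)$ has an $i$-test for some finite subfamily $\bq_b$ of the free family in (A1). Given finitely many such $b$, the union of the families $\bq_b$ is $i$-free and witnesses (A2).

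Now return to the ground model. Order the invariant names for nonempty closed subsets of $\mathcal X$ by forced inclusion. Up to forced equality they form a set. The intersection of a chain has an invariant name, and it is forced to be nonempty by compactness. By Zorn's lemma there is a minimal such name $\dot{\mathcal Y}$.

Let $\dot{\mathbb Q}$ name the set of finite partial functions from $n\times\mathcal B$ to $2$ that extend to a member of $\mathcal Y$, ordered by extension. Put $\PP_{\alpha+1}=\PP_\alpha*\dot{\mathbb Q}$. Since $\dot{\mathbb Q}$ is invariant, $\Gamma$ acts by $\pi(\mathsf p,\dot r)=(\pi\mathsf p,\pi\dot r)$. The union of the generic filter on $\mathbb Q$ is the characteristic function of a set $x_\alpha$ with an invariant name. Every finite restriction of it extends to an admissible set, so $x_\alpha$ satisfies (A1) and (A2). This gives (2) and (3).

To prove (1), fix $(\mathsf p,\dot r)\in\PP_{\alpha+1}$. Let $\dot{\mathcal O}$ be a $\PP_\alpha$-name for the union of the basic open sets determined by $\pi\dot r$, over all $\pi\in\Gamma$ such that $\pi\mathsf p$ is in the generic filter. This name is invariant. So the trivial condition decides whether the closed set $\mathcal Y\setminus\mathcal O$ is empty. If it were forced to be nonempty, it would be forced to equal $\mathcal Y$ by minimality. That is impossible, because $\mathsf p$ forces that $\dot r$ extends to a member of $\mathcal Y$. Hence $\mathcal Y\subseteq\mathcal O$ is forced.

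Let $(\mathsf p',\dot r')$ be another condition. Then $\mathsf p'$ forces that some member of $\mathcal Y$, and hence of $\mathcal O$, extends $\dot r'$. So for some $\pi$, a common extension of $\mathsf p'$ and $\pi\mathsf p$ forces $\dot r'\cup\pi\dot r\in\dot{\mathbb Q}$. Thus $\pi(\mathsf p,\dot r)$ is compatible with $(\mathsf p',\dot r')$. This completes the definition of the iteration.

Force with $\PP_{\omega_1}$ and let $y=y_{\omega_1}$. It has an invariant name, so (c) follows from (1). The iteration has the countable chain condition and therefore preserves $\omega_1$. The sets $y_\alpha$ increase and $\mathcal B$ is countable, so $y=y_\alpha$ for some $\alpha<\omega_1$.

If $p_y(b)\ne\emptyset$ then $b\notin y$, so $(i,b)\notin x_\alpha$ for all $i$. Hence (b) follows from (A2) at step $\alpha$.

Finally, the families $\mathcal A_{i,\alpha}$ are countable. By Lemma~\ref{lemkill} there is $(Y,f)\in[T]$ such that $Y$ lies in no member of any of them. Suppose $(Y,f)\notin K_y$. Take the least $\beta$ such that $(Y,f)\in b$ for some $(i,b)\in x_\beta$. Then $\beta<\alpha$ and $(Y,f)\in K_{y_\beta}$. So $Y$ lies in $p_{y_\beta}(b)$, a member of $\mathcal A_{i,\alpha}$. This contradiction proves (a).
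\end{proof}

\subsection{The construction}

Work in the extension given by Proposition~\ref{propkernel}, and write $K$ and $p(b)$ for $K_y$ and $p_y(b)$. A piece $b$ is \emph{live} if $p(b)\ne\emptyset$. The \emph{length} of $(s,U)$ is $|s|$. A piece $(s',U')$ \emph{refines} $(s,U)$ if $s'$ extends $s$ and $U'\supseteq U$. We use two kinds of refinement of $b=(s,U)$:
\begin{itemize}
\item If $(Y,f)\in b\cap K$ and $N\ge|s|$, then $((Y\uhr N,f\uhr N),U)$ is live.
\item If $O$ is an $I$-c.e.\ open set, then $p((s,U\cup O))=p(b)\setminus O$.
\end{itemize}

A \emph{finite tree} is a tree $v\subseteq2^{\le\ell}$ together with the number $\ell=\ell(v)$. We write $v'\sqsupseteq v$ if $\ell(v')\ge\ell(v)$ and $v'\cap2^{\le\ell(v)}=v$. A computation with oracle $v$ may ask only about strings of length at most $\ell(v)$. For $\eta\in\omega^{<\omega}$, a piece $((\sigma,\tau),U)$ \emph{fits} $(v,\eta)$ if
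\[
|\sigma|\ge\max(\ell(v),|\eta|),\qquad\sigma\uhr\ell(v)\in v,\qquad\tau(j)\le\eta(j)\ \text{ for all }j<|\eta|.
\]
A refinement of a piece that fits $(v,\eta)$ also fits $(v,\eta)$.

\begin{definition}
A \emph{condition} is a triple $(v,\eta,L)$, where $L$ is a nonempty finite set of live pieces that fit $(v,\eta)$. A condition $(v',\eta',L')$ \emph{extends} it if $v'\sqsupseteq v$, $\eta'$ extends $\eta$, and every member of $L$ has a refinement in $L'$.
\end{definition}

\begin{proof}[Proof of Theorem~\ref{basis}]
We build a sequence of conditions, each extending the previous one, and let $V$ and $h$ be the unions of the first and second coordinates. Begin with the tree of height $0$, the empty string, and the piece given by the root of $T$ and $U=\emptyset$. This piece is live by Proposition~\ref{propkernel}(a). We alternate between growth steps and steps for the requirements
\[
\mathcal R_{i,e,l}:\quad\Phi_e^{D\oplus V}\text{ is not an }l\text{-enumeration of }S_i.
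\]

\medskip\noindent\emph{Growth steps.} Given $(v,\eta,L)$, choose $N$ larger than the lengths of all pieces in $L$. Replace each piece by a live refinement $((\sigma,\tau),U)$ of length $N$. Let $v'$ be the tree of height $N$ obtained by adding the strings $\sigma$ and their initial segments to $v$. Extend $\eta$ by one value, the largest of the numbers $\tau(|\eta|)$. The result is a condition extending $(v,\eta,L)$. The strings of length $N$ in $v'$ are exactly the strings $\sigma$, so $m'=N$ witnesses \eqref{eqcert} for $m=|\eta|+1$. Only growth steps will change $\eta$. Hence $V$ is infinite, $h$ is total, and \eqref{eqcert} holds.

\begin{claim}\label{claimpath}
If $b$ occurs in one of the conditions of the sequence, then $[V]$ meets the closure of $p(b)$.
\end{claim}

\noindent\emph{Proof of Claim.} Follow a chain of refinements $((\sigma,\tau),U)$ of $b$ through the later conditions. The lengths of these pieces tend to infinity, so the strings $\sigma$ converge to some $Y$. The pieces fit their conditions, so $Y\in[V]$. They are live, so each $\sigma$ has an extension in $p(b)$. \qed

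\medskip\noindent\emph{Satisfying $\mathcal R_{i,e,l}$.} Let $(v,\eta,L)$ be the current condition. For $k\ge1$ and $x\subseteq2^m$, let $R^k_{m,x}$ be the set of all $(Y_1,\dots,Y_k)$ for which there is $v'\sqsupseteq v$ with
\[
\Phi_e^{D\oplus v'}(m)\downarrow=x\qquad\text{and}\qquad Y_r\uhr\ell(v')\in v'\ \text{ for all }r.
\]
These are uniformly $D$-c.e.\ open sets. Call $(m,x)$ \emph{avoidable} if, for some $k\ge1$, there are live pieces $b_1,\dots,b_k$ that fit $(v,\eta)$ such that $p(b_1)\times\dots\times p(b_k)$ is disjoint from $R^k_{m,x}$. By Proposition~\ref{propkernel}(c), the set of avoidable pairs belongs to the ground model.

\medskip\noindent\textbf{Case 1.} For some $m$, the pair $(m,x)$ is avoidable for every $x\subseteq2^m$ with $|x|\le l$.

For each such $x$, add witnessing pieces to $L$. We claim that this satisfies the requirement. Suppose $\Phi_e^{D\oplus V}(m)=x$ with $x\subseteq2^m$ and $|x|\le l$, and let $b_1,\dots,b_k$ be the witnesses for $x$. By Claim~\ref{claimpath}, choose $Y_r\in[V]$ in the closure of $p(b_r)$ for each $r$. A sufficiently long initial part of $V$ shows that $(Y_1,\dots,Y_k)\in R^k_{m,x}$. Since $R^k_{m,x}$ is open, it meets $p(b_1)\times\dots\times p(b_k)$, a contradiction.

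\medskip\noindent\textbf{Case 2.} Otherwise.

Let $\psi(m)$ be the least $x\subseteq2^m$ with $|x|\le l$ such that $(m,x)$ is not avoidable. Then $\psi$ belongs to the ground model, so it is a selector. Write $L=\{b_1,\dots,b_k\}$. By Proposition~\ref{propkernel}(b), the sets $p(b_r)$ are $i$-coherent.

The conclusion of Lemma~\ref{lemproduct} fails for these sets, for $R^k_{m,x}$ and for $\psi$. Indeed, nonempty sets $p(b_r)\setminus O_r$ come from live refinements of the pieces $b_r$, and these would make $(m,\psi(m))$ avoidable. Hence the disjointness hypothesis of the lemma fails. That is, there are $m$, a set $x\subseteq2^m$ disjoint from $S_i$, and points $(Y_r,f_r)\in b_r\cap K$ with $(Y_1,\dots,Y_k)\in R^k_{m,x}$.

Let $v'$ witness this membership. Refine each $b_r$ along $(Y_r,f_r)$ to a length of at least $\ell(v')$, and let $L'$ be the resulting set of live pieces. Then $(v',\eta,L')$ is a condition extending $(v,\eta,L)$. It ensures that $\Phi_e^{D\oplus V}(m)=x$, which is disjoint from $S_i$.

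\medskip
All the requirements are satisfied, so the conclusion of Theorem~\ref{basis} holds in the extension. As noted at the start of Section~\ref{sectests}, it then holds in the ground model.
\end{proof}

\section{Splitting principles above Weak K\"onig's Lemma}\label{secsplit}

Recall the usual construction of $\omega$-models. Suppose countably many problems each preserve a property that $B$ has and that is closed downward under $\le_T$. Starting from $B$, join in solutions one at a time, treating every instance eventually. The resulting Turing ideal satisfies all the problems, and all of its members have the property.

\begin{lemma}\label{lemwwkl}
For every $B$ there is a set $S$ such that $B$ computes no bounded enumeration of $S$, while every $\omega$-model of $\RCA_0+\WWKL$ containing $B$ contains one.
\end{lemma}

\begin{proof}
This is Liu's observation \cite{Liu15}. Let $S$ consist of the strings $\sigma$ whose prefix-free complexity relative to $B$ is at least $|\sigma|-1$. The strings of length $m$ listed by a $B$-computable bounded enumeration have complexity $O(\log m)$, so $S$ has no such enumeration. The sequences with all initial segments in $S$ are the paths through a $B$-computable tree of positive measure, and each of them computes a $1$-enumeration of $S$.
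\end{proof}

\begin{proof}[Proof of Corollary~\ref{coraxiom}]
If $\Psf$ admits cone avoidance, then $\WKL_0+\Psf^*\vdash\Psf$ and $\Psf^*$ admits avoidance of bounded enumeration, by Theorem~\ref{main}. Conversely, $\WKL$ admits cone avoidance \cite{JS}. So does every sentence admitting avoidance of bounded enumeration, by Lemma~\ref{lemconverse} and Theorem~\ref{thdghpt}. The second assertion follows from Lemma~\ref{lemwwkl} and the construction above.
\end{proof}

By \cite{CLLY}, the model in Corollary~\ref{coraxiom} satisfies $\TT^2_k$ for every $k$.

We turn to Theorem~\ref{thsplit}. Say that a problem has an avoidance property \emph{above $B$} if the defining condition holds for all $D\ge_TB$. The following is a direct combination of theorems of Martin and of Posner and Robinson.

\begin{lemma}\label{lemdich}
Assume analytic determinacy. A $\Pi^1_2$ sentence $\Psf$ either implies $\ACA$ on a cone or admits cone avoidance above some set $B$.
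\end{lemma}

\begin{proof}
Let $\mathcal W$ be the class of sets $W$ for which there is an instance $X\le_TW$ all of whose solutions $Y$ satisfy $W'\le_TW\oplus Y$. This class is $\Pi^1_1$ and closed under Turing equivalence. By Martin's cone theorem \cite{Mar}, it contains a cone or is disjoint from a cone.

If $\mathcal W$ contains the cone above $B$, then every $\omega$-model of $\RCA_0+\Psf$ containing $B$ is closed under the jump.

Suppose $\mathcal W$ is disjoint from the cone above $B$. Let $D\ge_TB$, $X\le_TD$ and $C\not\le_TD$. By the Posner--Robinson theorem \cite{PR} relative to $D$, there is $W\ge_TD$ with $W'\le_TW\oplus C$. Since $W\notin\mathcal W$, the instance $X$ has a solution $Y$ with $W'\not\le_TW\oplus Y$. Then $C\not\le_TD\oplus Y$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thsplit}]
(i) By Lemma~\ref{lemdich}, $\Psf$ admits cone avoidance above some $B$. Let $D\ge_TB$ and $X\le_TD$. Consider the problem whose only instance is $D$ and whose solutions are the $\Psf$-solutions to $X$. It admits cone avoidance, so by Theorem~\ref{thdghpt} its class of solutions satisfies (H) with $n=1$. As in the proof of Theorem~\ref{main}, it follows that $\Psf^*$ admits avoidance of bounded enumeration above $B$. By Lemma~\ref{lemwwkl}, every set belongs to an $\omega$-model of $\RCA_0+\Psf^*$ in which $\WWKL$ fails.

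If $\Psf$ is also strictly above $\WKL$, it is equivalent to $\WKL\wedge\Psf^*$ by Theorem~\ref{main}(i). We have just seen that $\Psf^*$ does not imply $\WKL$. Nor does $\WKL$ imply $\Psf^*$, since it would then imply $\Psf$.

(ii) Suppose neither $\Psf_0$ nor $\Psf_1$ implies $\ACA$. By Lemma~\ref{lemdich}, both admit cone avoidance above some $B$. Then every $D\ge_TB$ belongs to an $\omega$-model of $\RCA_0+\Psf_0+\Psf_1$ that omits $D'$. So $\Psf_0\wedge\Psf_1$ does not imply $\ACA$.

(iii) Suppose first that $\Psf$ does not imply $\ACA$. The disjunction $\Psf\vee\WKL$ can be written as a $\Pi^1_2$ sentence. By Theorem~\ref{main}(i), $\Psf$ is equivalent to $(\Psf\vee\WKL)\wedge\Psf^*$. By (i), $\Psf^*$ does not imply $\WWKL$, so it is not equivalent to $\Psf$. Hence $\Psf$ is equivalent to $\Psf\vee\WKL$, which means that $\WKL$ implies $\Psf$.

Now suppose that $\Psf=\forall X\exists Y\,\theta(X,Y)$ implies $\ACA$. Let $\Psf^\dagger$ state that for every $X$ there is either a solution to $X$ or a function $g$ whose limit $\lim_sg(\cdot,s)$ is a solution to $X$. This is a $\Pi^1_2$ consequence of $\Psf$, and $\Psf$ is equivalent to $\ACA\wedge\Psf^\dagger$. Since $\Psf$ is true, $\Psf^\dagger$ admits cone avoidance by Lemma~\ref{lemlimit}. So $\Psf^\dagger$ does not imply $\ACA$ and is not equivalent to $\Psf$. Hence $\Psf$ is equivalent to $\ACA$.
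\end{proof}

\section{Conclusion}

Theorem~\ref{thsplit} leaves at most two indecomposable true $\Pi^1_2$ sentences that imply $\WKL$, up to equivalence on a cone. One is $\ACA$. We have not been able to decide the status of the other.

\begin{question}
Is $\WKL$ indecomposable? Is $\WWKL$?
\end{question}

Our proof of Theorem~\ref{basis} uses an uncountable iteration of forcing, and gives no useful bound on the tree $V$.

\begin{question}
If $T$ and the sets $S_i$ are arithmetical in $D$, can $V$ be chosen arithmetical in $D$? Can Theorem~\ref{thsplit} be proved in $\mathsf{ZFC}$?
\end{question}

The sentence $\Psf^*$ is defined uniformly, and for a particular $\Psf$ one may hope for a more informative factor.

\begin{question}
Is Day's principle on almost periodic points \cite{Day} equivalent to the conjunction of $\WKL$ with a natural dynamical or combinatorial principle that avoids bounded enumerations?
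\end{question}

\end{document}
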